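\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\langle}
\newcommand{\Ra}{\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cz}{Calder\'{o}n--Zygmund\ }

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Universality of the two weight problem]{The two weight problem for a typical singular integral contains every matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for a generic convolution \cz kernel of smoothness $\gamma<n$ in $\R^n$, an arbitrary matrix can be encoded in a pair of measures with small $A_2$ constant. It follows that for such operators the weak type estimates for the operator and its adjoint do not imply the strong type estimate. Testing on all sets and on all polynomials restricted to cubes does not imply it either.
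\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $K$ be a \cz kernel in $\R^n$. The two weight problem asks for which measures $\sigma$, $\omega$ the operator
$$
T_\sigma f(x)=\int K(x-y)f(y)\,d\sigma(y)
$$
is bounded from $L^2(\sigma)$ to $L^2(\omega)$. Nazarov, Treil and Volberg \cite{NTV} solved the dyadic version. For a Haar multiplier, or any well localized operator, it is enough to test the operator and its adjoint on indicators of cubes, just as in Sawyer's theorem \cite{S} on positive kernels. Their aim was a real variable criterion for the Hilbert transform and for general \cz operators.

For the Hilbert transform the criterion was found by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}, see also Hyt\"onen \cite{H}. For the vector Riesz transform it was found very recently by Li, Shen, Volberg and Wick \cite{LSVW}. The answer is again testing on indicators. Since testing for the adjoint follows from the weak type estimate, all these theorems contain the following principle:
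\begin{quote}
\emph{if the $A_2$ condition holds, and the operator and its adjoint are of weak type $(2,2)$, then the operator is bounded.}
\end{quote}
For general kernels this principle is known under additional assumptions: pivotal or energy conditions \cite{NTV2,SSU1}, doubling measures and smooth kernels \cite{ASU}, or a single $A_2$ weight \cite{PTV}. It is much weaker than a $T1$ theorem, because it lets us test on \emph{all} sets.

We prove that the principle is false, and that it fails for \emph{most} classical singular integrals. Take for example the kernels $\Omega(x/|x|)|x|^{-n}$, $n\ge2$, where $\Omega\in C^1(S^{n-1})$ is real and has mean zero. For a residual set of $\Omega$ the following holds. Given any matrix $A$, there are measures with $A_2$ constant as small as we please for which the norm of $T_\sigma$ is almost exactly $\|A\|$, while the two weak type norms are controlled by the lengths of the rows and columns of $A$.

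So a necessary and sufficient condition for one such operator has to estimate the norm of an arbitrary matrix, signs included. Testing sees only its rows and columns. On the line the same happens for kernels that are arbitrarily close to $1/x$ in any H\"older class of order less than one.

Our starting point is the example of Lacey, Sawyer and Uriarte-Tuero \cite{LSU} showing that the pivotal condition is not necessary. It consists of a Cantor measure and point masses at the zeros of its Hilbert transform. A related construction is in \cite{RS}. That derivatives of the kernel can cancel too, so that energy conditions are not necessary, was shown in \cite{SSU2}; see also \cite[Section 1.3]{LSVW}. In these examples the operator is bounded. The new step here is to replace each point mass by a small copy of a previously constructed pair of measures, and to attach one more column of the matrix to all these copies by a small change of the kernel.

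The construction works for every smoothness $\gamma<n$. We prove nothing about smoother kernels, and we do not exclude criteria of a different nature from testing.

\section{Universal kernels: formal definitions and main results}

\subsection{Main definitions}
All functions and matrices are real. A \emph{smooth kernel} is a function $K\in C^\infty(\R^n\setminus\{0\})$ such that
\begin{itemize}
\item if $n\ge2$, then $K(x)=\Omega(x/|x|)|x|^{-n}$ with $\int_{S^{n-1}}\Omega=0$;
\item if $n=1$, then $K$ is odd and $K(2x)=K(x)/2$.
\end{itemize}
For $\gamma>0$ let $\cK^\gamma$ be the completion of the smooth kernels in the norm $\|\cdot\|_\gamma$ of $C^\gamma(\{1\le|x|\le4\})$. Every $K\in\cK^\gamma$ defines a \cz operator bounded in the non-weighted $L^2$. For $n\ge2$ the space $\cK^1$ is the class of $C^1$ kernels from the Introduction.

Fix a smooth non-decreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For $\tau=(a,b)$ put $\chi_\tau(x)=\chi(|x|/a)\chi(b/|x|)$. Let $T^\tau_\sigma:L^2(\sigma)\to L^2(\omega)$ be the operator with kernel $(\chi_\tau K)(x-y)$, and let $T^{\tau*}_\omega$ be its adjoint. If the measures have disjoint finite supports, then $T_\sigma=T^\tau_\sigma$ for a suitable $\tau$.

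We use the $A_2$ constant with tails on both measures,
$$
[\sigma,\omega]^2=\sup_{z\in\R^n,\ t>0}\ \int\frac{t^n\,d\sigma(y)}{(t+|y-z|)^{2n}}\int\frac{t^n\,d\omega(x)}{(t+|x-z|)^{2n}} .
$$
Up to a constant it dominates the classical $A_2$ constant and the one-tailed constants of \cite{H,LSVW}.

For $1\le p\le2$ the Lorentz norm is normalized by
$$
\|f\|_{L^{2,p}(\sigma)}^p=p\int_0^\infty t^{p-1}\sigma\{|f|>t\}^{p/2}\,dt .
$$
It is non-increasing in $p$, and for $p=2$ it is the $L^2$ norm.

Let $\cP_d$ be the set of functions $q\1_Q$, where $Q$ is a cube with sides parallel to the axes and $q$ is a polynomial of degree at most $d$. Let $D=D(d)$ be the dimension of the space of such polynomials. Testing on $\cP_d$ is the polynomial testing of \cite{RSW,LSVW}, and $d=0$ gives Sawyer's condition.

Finally, $|\cdot|_p$ is the $\ell^p$ norm and $\|A\|_{p\to2}$ is the norm of a matrix from $\ell^p$ to $\ell^2$. Thus $\|A\|_{1\to2}$ is the largest length of a column. By $|A|$ we denote the matrix with entries $|a_{ij}|$.

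\subsection{Two weight estimates}

\begin{thm}\label{t1}
Let $n\ge1$ and $0<\gamma<n$. There is a dense $G_\delta$ set of kernels $K\in\cK^\gamma$ with the following property. For every square matrix $A$, every $d\ge0$ and every $\e>0$ there are measures $\sigma$, $\omega$ with disjoint finite supports such that
\begin{enumerate}
\item $[\sigma,\omega]<\e$;
\item for all $p\in[1,2]$
$$
\Bigl|\,\|T_\sigma\|_{L^{2,p}(\sigma)\to L^2(\omega)}-\|A\|_{p\to2}\Bigr|<\e ;
$$
\item for all $p\in[1,2]$ and all $\tau$
\begin{align*}
\|T^\tau_\sigma\|_{L^{2,p}(\sigma)\to L^2(\omega)}&\le\bigl\||A|\bigr\|_{p\to2}+\e,\\
\|T^{\tau*}_\omega\|_{L^{2,p}(\omega)\to L^2(\sigma)}&\le\bigl\||A^*|\bigr\|_{p\to2}+\e;
\end{align*}
\item for all $f\in\cP_d$ and all $\tau$
\begin{align*}
\|T^\tau_\sigma f\|_{L^2(\omega)}&\le\bigl(2\sqrt D\,\|A\|_{1\to2}+\e\bigr)\|f\|_{L^2(\sigma)},\\
\|T^{\tau*}_\omega f\|_{L^2(\sigma)}&\le\bigl(2\sqrt D\,\|A^*\|_{1\to2}+\e\bigr)\|f\|_{L^2(\omega)}.
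\end{align*}
\end{enumerate}
\end{thm}

We call such kernels \emph{universal}. Note that the kernel is chosen first, and the matrix is encoded in the measures alone.

\begin{thm}\label{t2}
Let $K$ be universal. There are locally finite measures $\sigma$, $\omega$ with disjoint supports and $[\sigma,\omega]<\infty$ such that, uniformly in $\tau$,
\begin{enumerate}
\item for every $p\in[1,2)$ the operators $T^\tau_\sigma:L^{2,p}(\sigma)\to L^2(\omega)$ and $T^{\tau*}_\omega:L^{2,p}(\omega)\to L^2(\sigma)$ are bounded;
\item for every $d$ both operators satisfy the $L^2$ estimate on $\cP_d$.
\end{enumerate}
Nevertheless $\sup_\tau\|T_\sigma^\tau\|_{L^2(\sigma)\to L^2(\omega)}=\infty$.
\end{thm}

\begin{rem}
Statement (1) with $p=1$ gives
$$
\int|T^\tau_\sigma f|^2\,d\omega\le C\sigma(E)\qquad\text{for all sets $E$ and all }|f|\le\1_E,
$$
and the same for the adjoint. By duality, (1) also says that both operators map $L^2$ into $L^{2,q}$ for every $q\in(2,\infty]$. In particular they are of weak type $(2,2)$.

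Degeneracy of the kernel is not the cause of the failure. Universal kernels are dense, so on the line there are universal kernels with $|xK(x)-1|<\e$ everywhere. Point masses are not the cause either, see Remark \ref{r:weights}.
\end{rem}

\section{Mixtures of a matrix}

\subsection{Heuristics and formal definition}
A matrix is a two weight operator between two measures with $M$ atoms each, and we are free to choose the masses. If the masses are lacunary, an indicator sees essentially one atom, so testing on sets sees one column at a time.

A \cz operator with small $A_2$ constant cannot act in this way on a few atoms. We will see that it can be close to an \emph{average} of a great many such operators, and that averaging preserves the norms we care about.

Fix an $M\times M$ matrix $A=(a_{ij})$, a degree $d$, and $\lambda\in(0,1)$.

\begin{dfn}
A \emph{mixture of depth} $k$, $0\le k\le M$, consists of
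\begin{itemize}
\item random points $X_1,\dots,X_M,Y_1,\dots,Y_k$ of $\R^n$, defined on one probability space, whose ranges are finite and pairwise disjoint;
\item numbers $m_1,\dots,m_k>0$ with $m_j\le\lambda m_{j+1}$;
\item a positive function $w$ on the ranges of the $X_i$, with $w(X_i)\le\lambda w(X_{i+1})$.
\end{itemize}
Define the measures $\sigma$, $\omega$ by
$$
\int f\,d\sigma=\E\sum_j m_jf(Y_j),\qquad \int g\,d\omega=\E\sum_i w(X_i)g(X_i),
$$
and define random vectors in $\R^M$ by
$$
Uf=\bigl(\sqrt{m_j}\,f(Y_j)\bigr)_j,\qquad Vg=\bigl(\sqrt{w(X_i)}\,g(X_i)\bigr)_i ,
$$
where the coordinates of $Uf$ with $j>k$ are zero. We require in addition that
\begin{equation}\label{dualpoly}
\E|Vg|_1^2\le4D\,\|g\|^2_{L^2(\omega)}\qquad\text{for all }g\in\cP_d .
\end{equation}
The \emph{model operator} $P:L^2(\sigma)\to L^2(\omega)$ of the mixture is given by
$$
\La Pf,g\Ra_\omega=\E\,(AUf,Vg).
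$$
\end{dfn}

Note that $\E|Uf|_2^2=\|f\|^2_{L^2(\sigma)}$ and $\E|Vg|_2^2=\|g\|_{L^2(\omega)}^2$.

For a function $G(x,y)$ on $\supp\omega\times\supp\sigma$ let $\|G\|$ be the norm of the integral operator $L^2(\sigma)\to L^2(\omega)$ with kernel $G$. We write $P(x,y)$ for the kernel of $P$, and we regard $K$ and $\chi_\tau$ as functions of $x-y$. In this notation
\begin{equation}\label{H}
[\sigma,\omega]=\sup_{z,t}\|H_{z,t}^n\|,\qquad
H_{z,t}(x,y)=\frac{t}{(t+|x-z|)(t+|y-z|)}\le\frac1{|x-y|},
\end{equation}
because the kernel $H^n_{z,t}$ has rank one.

Let $\Lambda$ be the least constant $\Lambda\ge1$ such that $\E|Uf|_1^2\le\Lambda\|f\|^2_{L^2(\sigma)}$ for all $f\in\cP_d$. The \emph{defect} of the mixture with respect to $K$ is
\begin{equation}\label{defect}
\sup_\tau\|\chi_\tau(K-P)\|+[\sigma,\omega]+(\Lambda-1).
\end{equation}

\subsection{Estimates of the model operator}

\begin{lm}\label{l:model}
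Let $1\le p\le2$. For every mixture
$$
\bigl(\E|Uf|_p^2\bigr)^{1/2}\le\frac{\|f\|_{L^{2,p}(\sigma)}}{1-\sqrt\lambda},\qquad
\bigl(\E|Vg|_p^2\bigr)^{1/2}\le\frac{\|g\|_{L^{2,p}(\omega)}}{1-\sqrt\lambda}.
$$
If the depth is $M$, then
$$
\|A\|_{p\to2}\le\|P\|_{L^{2,p}(\sigma)\to L^2(\omega)}\le(1-\sqrt\lambda)^{-1}\|A\|_{p\to2}.
$$
\end{lm}

\begin{proof}
Let $m(t)$ be the sum of $m_j$ over those $j$ for which $|f(Y_j)|>t$. Then $\E\, m(t)=\sigma\{|f|>t\}$. By lacunarity, the sum of $m_j^{p/2}$ over the same $j$ is at most $(1-\sqrt\lambda)^{-1}m(t)^{p/2}$. Hence
$$
|Uf|_p^p\le(1-\sqrt\lambda)^{-1}\,p\int_0^\infty t^{p-1}m(t)^{p/2}\,dt .
$$
Minkowski's inequality in $L^{2/p}$ of the probability space gives the first estimate. The proof for $V$ is the same, and the upper bound for $P$ follows by Cauchy--Schwarz.

Given $u,v\in\R^M$, put $f=u_j/\sqrt{m_j}$ on the range of $Y_j$ and $g=v_i/\sqrt w$ on the range of $X_i$. Then $Uf=u$ and $Vg=v$, so $\La Pf,g\Ra_\omega=(Au,v)$ and $\|g\|_{L^2(\omega)}=|v|_2$. The range of $Y_j$ has $\sigma$-measure $m_j$ and $t\mapsto t^{p/2}$ is subadditive, so $\|f\|_{L^{2,p}(\sigma)}\le|u|_p$. This gives the lower bound.
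\end{proof}

\subsection{From mixtures to universal kernels}
The main work is in the following statement, which is proved in Section \ref{s3}.

\begin{thm}\label{t3}
Let $0<\gamma<n$ and $\theta>0$. Let $K$ be a smooth kernel, and suppose a mixture of depth $k<M$ has defect $\beta$ with respect to $K$. Then there are a smooth kernel $K'$ with $\|K'-K\|_\gamma<\theta$ and a mixture of depth $k+1$ whose defect with respect to $K'$ is less than $\beta+\theta$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{t1}]
We first construct a mixture of depth $0$. Take distinct non-random points $X_1,\dots,X_M$ such that no non-zero polynomial of degree at most $d$ vanishes at $D$ of them, and put $w(X_i)=\lambda^{-i}$.

Let $g=q\1_Q$. If $Q$ contains at most $D$ of the points, then $|Vg|_1\le\sqrt D|Vg|_2$. Otherwise the values of $q$ at the $D$ points of $Q$ with the largest indices control its values at the other points, with a constant $C$ depending only on the points. Hence $|Vg|_1\le(\sqrt D+CM\sqrt\lambda)|Vg|_2$. So \eqref{dualpoly} holds for all small $\lambda$. Here $\sigma=0$, and the defect is $0$ for every kernel.

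For $\e_0\in(0,1)$ let $\mathcal U(A,d,\e_0)$ be the set of $K\in\cK^\gamma$ for which there is a mixture of depth $M$, with some $\lambda<\e_0$, of defect less than $\e_0$. This set is open, since the defect of a fixed mixture depends continuously on finitely many values of $K$. It is dense, as we see by starting with any smooth kernel and applying Theorem \ref{t3} $M$ times. By Baire's theorem, the intersection of these sets over all $d$, all rational $\e_0$ and all rational matrices $A$ is a dense $G_\delta$.

Let $K$ belong to this intersection. By approximation we may assume that $A$ is rational. Take $\e_0$ small, depending on $A$ and $\e$, and take the corresponding mixture. Statement (1) is clear, and (2) follows from Lemma \ref{l:model} and $\|K-P\|<\e_0$.

The bilinear form of the kernel $\chi_\tau P$ is $\E(A_\tau Uf,Vg)$, where the random matrix $A_\tau$ has entries $\chi_\tau(X_i-Y_j)a_{ij}$. Its absolute value is therefore at most
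$$
\bigl\||A|\bigr\|_{p\to2}\,\bigl(\E|Uf|_p^2\bigr)^{1/2}\|g\|_{L^2(\omega)},
$$
and there is a symmetric bound with $A^*$ and $V$. Together with Lemma \ref{l:model} and $\|\chi_\tau(K-P)\|<\e_0$, these bounds give (3). With $p=1$, \eqref{dualpoly} and $\Lambda<2$ they give (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $A_k$ be the $M\times M$ matrix with all entries equal to $k/M$. Then $\|A_k\|_{p\to2}=kM^{1/2-1/p}$. Choose $M$ so large that $2\sqrt{D(k)}\,\|A_k\|_{p\to2}\le2^{-k}$ for $p\le2-1/k$. Let $\sigma_k$, $\omega_k$ be given by Theorem \ref{t1} with $A=A_k$, $d=k$ and $\e=2^{-k}$. Translate these pairs so far apart that $\sigma=\sum\sigma_k$ and $\omega=\sum\omega_k$ are locally finite, all the supports are disjoint, and
$$
\sum_{k\ne l}\iint|x-y|^{-2n}\,d\sigma_k(y)\,d\omega_l(x)\le1 .
$$
For the kernels $\chi_\tau K$ and $H^n_{z,t}$, the interaction between different pairs then has bounded Hilbert--Schmidt norm. For fixed $p<2$ and $d$, the bounds (1), (3) and (4) of Theorem \ref{t1} for the individual pairs are summable in $k$. This proves all the estimates. On the other hand, by (2) of Theorem \ref{t1}, the $L^2$ norm on the $k$th pair is at least $k-1$.
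\end{proof}

\begin{rem}\label{r:weights}
Apart from the statements about $\cP_d$, both theorems hold with absolutely continuous measures. Add to the points $X_i$, $Y_j$ independent random vectors with smooth densities supported in $B(0,\beta)$, and extend $w$ and $P$ as constants on the resulting balls. The proof of Lemma \ref{l:model} does not change, and $\chi_\tau(K-P)$ changes by $o(1)$ as $\beta\to0$, uniformly in $\tau$.

For $t\ge\sqrt\beta$ the kernel $H_{z,t}$ changes by a factor $1+o(1)$. For $t<\sqrt\beta$ it is $o(1)$ unless $x$ or $y$ lies in the ball nearest to $z$. For these pairs use $H_{z,t}\le|x-y|^{-1}$. For the original atoms this bound is the limit of $H_{z_0,t}$ as $t\to0$, where $z_0$ is the center of that ball. So $[\sigma,\omega]$ increases by at most $o(1)$.
\end{rem}

\section{Proof of Theorem \ref{t3}}\label{s3}

Here is the plan. We build a Cantor measure with $N$ generations, and at each node we put a copy of the old mixture, of relative size $\delta$. Scaling makes the total $\sigma$-mass of the copies of order $N\delta^{2n}$. To attach the new column we change the kernel by about $N^{-1/2}$ at scale $\delta$, which costs $N^{-1/2}\delta^{-\gamma}$ in $\cK^\gamma$. Both quantities can be made small precisely when $\gamma<n$.

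\subsection{Balanced configurations}
Call $x,x'\ne0$ \emph{equivalent} if $x'=tx$, where $t>0$ when $n\ge2$, and $t=\pm2^j$, $j\in\mathbb Z$, when $n=1$. Fix a countable dense set $Z\subset\R^n\setminus\{0\}$ in which any two points are non-equivalent and differ in every coordinate.

\begin{lm}\label{l:frame}
Let $K$ be a smooth kernel. Every non-empty finite subset of $Z$ is contained in a set $\{\zeta_1,\dots,\zeta_L\}\subset Z$ for which there are $\pi_l>0$, $\sum\pi_l=1$, such that
$$
\Phi(x):=\sum_l\pi_lK(\zeta_l+x)=O(|x|^n),\qquad x\to0 .
$$
\end{lm}

\begin{proof}
We claim that if $q$ is a polynomial and $q(\partial)K\ge0$ on $\R^n\setminus\{0\}$, where $\deg q<n$, then $q(\partial)K\equiv0$. For $n=1$ this holds because $K$ is odd.

Let $n\ge2$. The function $e\mapsto\int_{\{u\cdot e>0\}}\Omega(u)\,du$ on the sphere is continuous, and it is odd because $\Omega$ has mean zero. So it vanishes at some $e$ and at $-e$. The integral of $K$ over the hyperplane $\{x\cdot e=t\}$, $t\ne0$, converges absolutely. It equals $1/|t|$ times the integral of $\Omega$ over the corresponding hemisphere, so it is zero. Differentiating with respect to translations, we see that $q(\partial)K$ also has integral zero over each such hyperplane. This proves the claim.

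Let $J(\zeta)$ be the vector of all derivatives of $K$ at $\zeta$ of order less than $n$, and let $W$ be the linear span of $\{J(\zeta):\zeta\in Z\}$. By the claim and the density of $Z$, no non-zero linear functional on $W$ is non-negative on all these vectors. Therefore the convex cone they generate is all of $W$. In particular it contains $-\sum J(\zeta)$, where the sum is over the given finite set. This gives a relation $\sum\pi_lJ(\zeta_l)=0$ with positive coefficients, which we normalize.
\end{proof}

From now on $K$ and the old mixture are fixed. We write $|\sigma|$, $|\omega|$ for the total masses of its measures. Using Lemma \ref{l:frame}, choose $\zeta_l$, $\pi_l$ so that
\begin{itemize}
\item $L\ge2$, and no non-zero polynomial of degree at most $d$ vanishes at all the points $-\zeta_l$;
\item if $n\ge2$, then $\zeta_1$ is not parallel to $\xi-\xi'$ for any distinct $\xi,\xi'\in\supp\omega$.
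\end{itemize}

We will choose three small parameters $\alpha$, $\delta$, $r$, \emph{in this order}. The last two are powers of $2$. Put
$$
N=\lfloor\delta^{-n-\gamma}\rfloor,\qquad \eta=\frac{N\delta^{2n}}{\alpha^2},\qquad \kappa=\frac1{\alpha\sqrt N}.
$$
Since $\gamma<n$,
\begin{equation}\label{small}
\eta\to0\quad\text{and}\quad\kappa\delta^{-\gamma}\to0\qquad\text{as }\delta\to0 .
\end{equation}
Constants $c_0$, $C_0$ do not depend on $\alpha,\delta,r$. Constants $C$ may depend on $\alpha$, but not on $\delta,r$. By $o_r(1)$ we denote quantities that tend to $0$ as $r\to0$ with $\alpha$ and $\delta$ fixed.

\subsection{The new mixture}
Consider words $I=l_1\dots l_j$ in the alphabet $\{1,\dots,L\}$, of length $|I|=j\le N$. Words of length $N$ are \emph{leaves}, and shorter words are \emph{nodes}. Put
$$
\pi_I=\pi_{l_1}\cdots\pi_{l_j},\qquad \ell_I=r^{|I|},\qquad z_\varnothing=0,\qquad z_{Il}=z_I-\ell_I\zeta_l .
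$$
For a node $I$ put
$$
\varphi_I(\xi)=z_I+\delta\ell_I\xi,\qquad s_I=\frac{\eta\pi_I}N,\qquad t_I=\frac{\alpha^2\ell_I^{2n}}{\pi_I}.
$$
Then
\begin{equation}\label{scaling}
\sqrt{s_It_I}=(\delta\ell_I)^n .
\end{equation}

Independently of the old random points, choose a node $I$ with probability $\pi_I/N$. Then choose a leaf $J$ beginning with $I$, with probability $\pi_J/\pi_I$. Define
\begin{gather*}
X_i'=\varphi_I(X_i),\qquad Y_j'=\varphi_I(Y_j)\ \ (j\le k),\qquad Y'_{k+1}=z_J,\\
w'(\varphi_I(\xi))=\frac{Nt_I}{\pi_I}\,w(\xi),\qquad m_j'=\eta m_j\ \ (j\le k),\qquad m'_{k+1}=1 .
\end{gather*}
Thus $\omega'=\sum_It_I(\varphi_I)_*\omega$. The measure $\sigma'$ is $\sum_Is_I(\varphi_I)_*\sigma$ plus a mass $\pi_J$ at $z_J$ for each leaf $J$.

Every point of the new supports comes with a word: $I$ for a point of the copy $\varphi_I(\supp\sigma\cup\supp\omega)$, and $J$ for the leaf point $z_J$. A point with word $I$, where $I$ is a node, lies within $C_0\delta\ell_I$ of $z_I$. A point whose word begins with $Il$ lies within $C_0r\ell_I$ of $z_I-\ell_I\zeta_l$. So for small $\delta$ and $r$ we have the following separation property.
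\begin{equation}\label{sep}
\parbox{0.85\textwidth}{If two points have different words, and $I$ is the longest common beginning of these words, then the distance between the points is between $c_0\ell_I$ and $C_0\ell_I$.}
\end{equation}

In particular the new ranges are pairwise disjoint. The masses are lacunary as soon as $\eta m_k\le\lambda$. Condition \eqref{dualpoly} is inherited, because $\cP_d$ is invariant under the maps $\varphi_I$ and $\E|V'g|_1^2=\sum_It_I\E|V(g\circ\varphi_I)|_1^2$. So we have a mixture of depth $k+1$.

Let $S_I$ be the set of points of $\supp\sigma'$ whose word begins with $I$. For a node $I$ let $B_I=\bigcup_lS_{Il}$. Then
\begin{equation}\label{mass}
\sigma'(S_I)=\pi_I\Bigl(1+\eta|\sigma|\,\frac{N-|I|}N\Bigr)\le2\pi_I,\qquad \sigma'(S_{Il})=\pi_l\,\sigma'(B_I).
\end{equation}
The points of $B_I$ that are not leaf points have total mass at most $\eta|\sigma|\pi_I$.

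Let $x=\varphi_I(\xi)\in\supp\omega'$ and $y\in\supp\sigma'$. We call the pair $(x,y)$
\begin{itemize}
\item \emph{inner} if $y=\varphi_I(\upsilon)$ with $\upsilon\in\supp\sigma$;
\item \emph{principal}, with node $I$, if $y\in B_I$;
\item \emph{far} if $y\notin S_I$.
\end{itemize}
Let $h=a_{i,k+1}/\sqrt w$ on the range of $X_i$, and let $\La f\Ra_I$ be the $\sigma'$-average of $f$ over the \emph{leaf points} in $S_I$. By the definition of the model operator,
\begin{multline*}
\La P'f,g\Ra_{\omega'}=\sum_I\sqrt{s_It_I}\,\La P(f\circ\varphi_I),g\circ\varphi_I\Ra_\omega\\
+\sum_I\sqrt{\pi_It_I/N}\,\La f\Ra_I\int h\,(g\circ\varphi_I)\,d\omega .
\end{multline*}
Dividing by the masses, we get the kernel:
\begin{equation}\label{P'}
P'(x,y)=\begin{cases}
(\delta\ell_I)^{-n}P(\xi,\upsilon)&\text{on inner pairs},\\
\ell_I^{-n}\kappa h(\xi)&\text{on principal pairs with $y$ a leaf point},\\
0&\text{otherwise}.
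\end{cases}
\end{equation}

\subsection{The new kernel}
For small $\delta$ there is a smooth kernel $\rho$, independent of $r$, such that for all $\xi\in\supp\omega$
\begin{equation}\label{rho}
\rho(\zeta_1+\delta\xi)=\frac{\kappa h(\xi)}{\pi_1},\qquad \rho(\zeta_l+\delta\xi)=0\ \ (l\ge2),\qquad \|\rho\|_\gamma\le C_0\kappa\delta^{-\gamma}.
\end{equation}

Indeed, let $n\ge2$. By the choice of $\zeta_1$, the directions of the vectors $\zeta_1+\delta\xi$ are at mutual distances at least $c_0\delta$. Put disjoint smooth bumps of radius comparable to $\delta$ at these points of the sphere, with the required heights, which are at most $C_0\kappa$. The bumps miss the directions of $\zeta_l+\delta\xi$, $l\ge2$, because $\zeta_l$ is not equivalent to $\zeta_1$. To get mean zero, subtract a multiple of a fixed smooth function that has integral $1$ and vanishes near the directions of all the $\zeta_l$.

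If $n=1$, put the bumps at the points $\zeta_1+\delta\xi$, and extend by oddness and by $\rho(2x)=\rho(x)/2$.

Set $K'=K+\rho$. By \eqref{small}, $\|K'-K\|_\gamma<\theta$ for small $\delta$. It remains to estimate the three terms of the defect \eqref{defect}.

\subsection{Inner and far pairs}\label{s:inner}
Let $G$ be one of the kernels $\chi_\tau(K'-P')$ and $H_{z,t}^n$. We split $G$ according to the three types of pairs.

The inner part is block diagonal, with one block for each node. Since $\delta\ell_I$ is a power of $2$, we have $K'(\delta\ell_Ix)=(\delta\ell_I)^{-n}K'(x)$. By \eqref{scaling} and \eqref{P'}, each block is unitarily equivalent to $\chi_{\tau'}(K+\rho-P)$, respectively $H^n_{z',t'}$, acting between the old measures, with rescaled parameters. So the norm of the inner part is at most
$$
\sup_\tau\|\chi_\tau(K-P)\|+C_0\|\rho\|_\gamma,\qquad\text{respectively}\qquad[\sigma,\omega].
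$$

On far pairs $|G|\le C|x-y|^{-n}$, and $|x-y|\ge c_0\ell_I/r$ by \eqref{sep}. The square of the Hilbert--Schmidt norm of the far part is therefore at most
$$
C\sum_It_I(r/\ell_I)^{2n}=C\alpha^2r^{2n}\sum_I\pi_I^{-1}=o_r(1).
$$

Only the principal pairs are left. A kernel on these pairs can be written as $\ell_I^{-n}b(x,y)$. If $G_b$ is the corresponding operator, then
\begin{equation}\label{principal}
\|G_bf\|_{L^2(\omega')}^2=\sum_I\frac{\alpha^2}{\pi_I}\int\Bigl|\int_{B_I}b(\varphi_I(\xi),y)f(y)\,d\sigma'(y)\Bigr|^2d\omega(\xi).
\end{equation}
In particular, $\sup|b|=o_r(1)$ implies $\|G_b\|=o_r(1)$.

\subsection{Why $T$ is close to the model operator}
Let $x=\varphi_I(\xi)$ and $y\in S_{Il}$. Then $(x-y)/\ell_I=\zeta_l+\delta\xi+o_r(1)$. By \eqref{P'} and \eqref{rho},
$$
\ell_I^n(K'-P')(x,y)=b_1+b_2+o_r(1),
$$
where
\begin{align*}
b_1&=K(\zeta_l+\delta\xi)-\Phi(\delta\xi)+\kappa h(\xi)\bigl(\pi_1^{-1}\1_{\{l=1\}}-1\bigr),\\
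b_2&=\Phi(\delta\xi)+\kappa h(\xi)\1_{\{y\text{ is not a leaf point}\}} .
\end{align*}

The term $b_2$ is small in absolute value. By Lemma \ref{l:frame} and \eqref{mass},
$$
\int_{B_I}b_2^2\,d\sigma'\le C_0(\delta^{2n}+\kappa^2\eta)\,\pi_I .
$$
Each point lies in at most $N$ of the sets $B_I$. So Cauchy--Schwarz in \eqref{principal} gives
$$
\|G_{\chi_\tau b_2}\|^2\le C_0\alpha^2N(\delta^{2n}+\kappa^2\eta)\le C\eta .
$$

The term $b_1$ is a weighted Haar function of $y$. Indeed, it is constant on each $S_{Il}$, and its integral over $B_I$ is zero by \eqref{mass} and the definition of $\Phi$. Also $|b_1|\le C_0$ once $\kappa\le1$.

Let $\Delta_I$ be the orthogonal projection in $L^2(\sigma')$ onto the functions that are supported on $B_I$, are constant on each $S_{Il}$, and have integral zero. These subspaces are mutually orthogonal, and
\begin{equation}\label{haar}
\Bigl|\int_{B_I}b_1f\,d\sigma'\Bigr|^2\le C_0\pi_I\|\Delta_If\|_{L^2(\sigma')}^2 .
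\end{equation}

Now insert the truncation. On principal pairs with $|I|=j$ we have $c_0r^j\le|x-y|\le C_0r^j$. So for small $r$ and all but at most two values of $j$, the factor $\chi_\tau$ is identically $0$ or identically $1$ on these pairs, and \eqref{haar} applies. For the exceptional values we use instead
$$
\Bigl|\int_{B_I}\chi_\tau b_1f\,d\sigma'\Bigr|^2\le C_0\pi_I\|f\1_{B_I}\|_{L^2(\sigma')}^2,
$$
and note that the sets $B_I$ with $|I|=j$ are disjoint. Then \eqref{principal} gives $\|G_{\chi_\tau b_1}\|\le C_0\alpha$.

Together with Section \ref{s:inner}, this shows that
\begin{multline}\label{e1}
\sup_\tau\|\chi_\tau(K'-P')\|\\
\le\sup_\tau\|\chi_\tau(K-P)\|+C_0\alpha+C\sqrt\eta+C_0\kappa\delta^{-\gamma}+o_r(1).
\end{multline}

\subsection{Why the $A_2$ constant stays small}
Fix $z$, $t$ and write $H=H_{z,t}$. On principal pairs $\ell_IH\le C_0$, by \eqref{H} and \eqref{sep}. Call a principal pair \emph{heavy} if $\ell_IH(x,y)>r^{1/4}$. The other principal pairs contribute $o_r(1)$ to the norm, uniformly in $z$ and $t$.

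We have
$$
H\le\frac1t,\qquad H\le\frac t{|x-z|\,|y-z|},
$$
and one of $|x-z|$, $|y-z|$ is at least $c_0\ell_I/2$. So for a heavy pair $t<\ell_Ir^{-1/4}$, and one of the points $x$, $y$ lies in the ball $\mathcal B=B(z,2tr^{-1/4}/c_0)$.

If there are heavy pairs, let $I_*$ be a longest word among their nodes. For small $r$,
$$
\operatorname{diam}\mathcal B\le4\ell_{I_*}r^{-1/2}/c_0<c_0\ell_{I_*}/r .
$$
The ball $\mathcal B$ contains a point whose word begins with $I_*$. By \eqref{sep}, the word of every point of the supports in $\mathcal B$ then begins with $I_*$.

Now take any heavy pair $(x,y)$, with node $I$, so that $|I|\le|I_*|$. If $x\in\mathcal B$, then $I=I_*$. If $y\in\mathcal B$, then the word of $y$ begins with both $I$ and $I_*$. In either case $I_*$ begins with $I$, and $y\in S_{I_*}$. So the square of the Hilbert--Schmidt norm of $H^n$ on the heavy pairs is at most
$$
C_0\alpha^2\sum_{I:\ I_*\text{ begins with }I}\frac{\sigma'(S_{I_*})}{\pi_I}\le\frac{2C_0\alpha^2}{1-\max_l\pi_l}.
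$$
Together with Section \ref{s:inner}, this gives
\begin{equation}\label{e2}
[\sigma',\omega']\le[\sigma,\omega]+C_0\alpha+o_r(1).
\end{equation}

\subsection{Why polynomials see only one column}
Let $f=q\1_Q\in\cP_d$ with $\|f\|_{L^2(\sigma')}=1$. Put $\beta_I^2=\eta\int|f\circ\varphi_I|^2d\sigma$, so that $\sum_I\pi_I\beta_I^2/N\le1$. We have
$$
|U'f|_1=\sqrt\eta\,|U(f\circ\varphi_I)|_1+|f(z_J)|,
$$
and the two terms are independent given $I$. Squaring and using the definition of $\Lambda$, we get
\begin{equation}\label{cross}
\E|U'f|_1^2\le\Lambda+2\sqrt\Lambda\,\sum_I\frac{\pi_I}N\,\beta_I\La|f|\Ra_I .
\end{equation}
Nodes for which no leaf point of $S_I$ lies in $Q$ contribute nothing to this sum.

Suppose all leaf points of $S_I$ lie in $Q$. Pick one leaf point $y_l$ in each $S_{Il}$. The points $(y_l-z_I)/\ell_I$ are within $C_0r$ of $-\zeta_l$. By the choice of the $\zeta_l$, for small $r$
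$$
\sup_{|x-z_I|\le\ell_I}|q(x)|^2\le C_0\sum_l\pi_l|q(y_l)|^2 .
$$
Averaging over the choice of the $y_l$ gives $\beta_I^2\le C_0\eta\La f^2\Ra_I$. Since $\sum_I\pi_I\La f^2\Ra_I/N\le1$, these nodes contribute at most $C_0\sqrt\eta$.

For each remaining node, one of the $2n$ hyperplanes containing the faces of $Q$ meets the convex hull of the leaf points of $S_I$. The points $\zeta_l$ differ in every coordinate. So for small $r$ such a hyperplane meets the convex hull of at most one of the sets $S_{Il}$ with a given $I$. The remaining nodes therefore lie on at most $2n$ branches of the tree.

Along a branch $\pi_I$ decays geometrically. By the dyadic Carleson embedding theorem, the sum of $\pi_I\La|f|\Ra_I^2$ over the remaining nodes is at most $C_0$. By Cauchy--Schwarz they contribute at most $C_0N^{-1/2}$ to \eqref{cross}. Thus
\begin{equation}\label{e3}
\Lambda'\le\Lambda+C_0\bigl(\sqrt\eta+N^{-1/2}\bigr).
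\end{equation}

Add \eqref{e1}, \eqref{e2} and \eqref{e3}. Choose first $\alpha$, then $\delta$ using \eqref{small}, and then $r$, so small that the defect increases by less than $\theta$. This proves Theorem \ref{t3}. \hfill\qed

\begin{thebibliography}{99}

\bibitem{ASU} M.~Alexis, E.~Sawyer and I.~Uriarte-Tuero, \emph{A weak to strong type $T1$ theorem for general smooth \cz operators with doubling weights, II}, arXiv:2111.06277.

\bibitem{H} T.~Hyt\"onen, \emph{The two-weight inequality for the Hilbert transform with general measures}, Proc. London Math. Soc. \textbf{117} (2018), 483--526.

\bibitem{L} M.~Lacey, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, II}, Duke Math. J. \textbf{163} (2014), 2821--2840.

\bibitem{LSSU} M.~Lacey, E.~Sawyer, C.-Y.~Shen and I.~Uriarte-Tuero, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, I}, Duke Math. J. \textbf{163} (2014), 2795--2820.

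\bibitem{LSU} M.~Lacey, E.~Sawyer and I.~Uriarte-Tuero, \emph{A two weight inequality for the Hilbert transform assuming an energy hypothesis}, J. Funct. Anal. \textbf{263} (2012), 305--363.

\bibitem{LSVW} J.~Li, C.-Y.~Shen, A.~Volberg and B.~Wick, \emph{Two-weight $T1$ theorem for the Riesz transform}, arXiv:2612.32079.

\bibitem{NTV} F.~Nazarov, S.~Treil and A.~Volberg, \emph{Two weight inequalities for individual Haar multipliers and other well localized operators}, Math. Res. Lett. \textbf{15} (2008), 583--597.

\bibitem{NTV2} F.~Nazarov, S.~Treil and A.~Volberg, \emph{Two weight estimate for the Hilbert transform and corona decomposition for non-doubling measures}, arXiv:1003.1596.

\bibitem{PTV} C.~P\'erez, S.~Treil and A.~Volberg, \emph{On $A_2$ conjecture and corona decomposition of weights}, arXiv:1006.2630.

\bibitem{RSW} R.~Rahm, E.~Sawyer and B.~Wick, \emph{Weighted Alpert wavelets}, arXiv:1808.01223.

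\bibitem{RS} M.~C.~Reguera and J.~Scurry, \emph{On joint estimates for maximal functions and singular integrals on weighted spaces}, Proc. Amer. Math. Soc. \textbf{141} (2013), 1705--1717.

\bibitem{S} E.~Sawyer, \emph{A characterization of two weight norm inequalities for fractional and Poisson integrals}, Trans. Amer. Math. Soc. \textbf{308} (1988), 533--545.

\bibitem{SSU1} E.~Sawyer, C.-Y.~Shen and I.~Uriarte-Tuero, \emph{A two weight theorem for $\alpha$-fractional singular integrals with an energy side condition and quasicube testing}, arXiv:1302.5093.

\bibitem{SSU2} E.~Sawyer, C.-Y.~Shen and I.~Uriarte-Tuero, \emph{Energy counterexamples in two weight \cz theory}, Int. Math. Res. Not. IMRN.

\end{thebibliography}

\end{document}
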